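\documentclass[12pt,leqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\E{\mathcal{E}}
\newcommand\G{\mathcal{G}^c}
\newcommand\ve{\varepsilon}
\newcommand\vp{\varphi}
\newcommand\reg{H\setminus\Sigma}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\spt}{spt}

\begin{document}

\begin{center}\Large\bf Bi-Lipschitz Splitting Factors of Positive Scalar Curvature\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
{\footnotesize\tableofcontents}

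\section{Introduction}

Schoen and Yau \cite{SY} showed that a smooth compact area minimizing hypersurface $H^n$ of a $\scal>0$-manifold is conformal to a $\scal>0$-manifold. For $n\ge 7$ the hypersurface may have a singular set $\Sigma$. Its regular part $\reg$ is still conformal to a $\scal>0$-manifold, but the conformal factor diverges at $\Sigma$. One may exploit this divergence and push $\Sigma$ to infinity, as in the recent work of Bi, Hao, He, Shi and Zhu \cite{B-Z}, Brendle and Wang \cite{BW} and Bi and Zhu \cite{BZ}. Here we study the opposite question: how much of the geometry of $H$ can a $\scal>0$-metric keep?

\subsection{Bi-Lipschitz Splitting Factors}

The closest earlier work is Lohkamp's theory of \textbf{minimal factors} \cite{L3}. He deforms the induced metric $g_H$ by a conformal factor of minimal growth. According to his main theorem, the completion is homeomorphic to $H$, has $\scal>0$-curved tangent cones and a singular set of codimension $\ge7$, is Ahlfors regular and supports Poincar\'e inequalities. The homeomorphism is not Lipschitz, and it is left open in \cite{L3} whether it preserves the dimensions of subsets of $\Sigma$.

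We show that positive scalar curvature can be reached without leaving the bi-Lipschitz class of $H$. For a homologically area minimizing hypersurface in a closed oriented $\scal>0$-manifold our results read as follows.

\medskip
\noindent\textbf{Bi-Lipschitz Splitting Factors}\, {\itshape There is a smooth metric $g^*$ on $\reg$, conformal to $g_H$ outside an arbitrarily small neighborhood of $\Sigma$, so that:
\begin{itemize}
\item $K^{-1}g_H\le g^*\le K g_H$ for a constant $K$. Thus the completion is \textbf{bi-Lipschitz} equivalent to $H$, and every subset of $\Sigma$ keeps its Hausdorff dimension.
\item $\scal(g^*)\ge K^{-1}$, and at each point of $\Sigma$ all blow-ups are \textbf{scaling invariant $\scal>0$-metrics} on tangent cones of $H$.
\item The completion is \textbf{Ahlfors $n$-regular} and supports \textbf{Poincar\'e} and \textbf{isoperimetric inequalities}. Its singular set is $(n-7)$-rectifiable of \textbf{finite $(n-7)$-measure}.
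\end{itemize}}

\noindent\textbf{Comparison with the Conformal Approach}\, It is necessary to leave the conformal class near $\Sigma$, even for the estimate $\dim\Sigma\le n-7$ alone. We give examples where every conformal $\scal\ge0$-metric that preserves the topology violates this estimate. In particular, the codimension statement of \cite{L3} does not hold for minimal factors. Our factors do satisfy it. They are built in three steps.
\begin{itemize}
\item We \emph{sharpen} cones. A minimizing cone $dr^2+r^2g_Y$ has $\scal\le0$, but on the sharper cone $2dr^2+r^2g_Y$ the conformal Laplacian has a better Hardy constant than the Laplacian of $\R^n$. The sharper cone is the graph of the distance to the tip. The gain survives when we take averages of distance-like functions to various sets of cone points.
\item This convexity lets us sharpen all approximate cones in $H$, on all scales at once, by one explicit $1$-form $\theta$ with $|\theta|\le1$. We need neither a stratification of $\Sigma$ nor the uniqueness of tangent cones.
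\item The improved Hardy constant gives a Liouville theorem for the conformal Laplacian of $g_H+\theta\otimes\theta$. From it we get a conformal factor that is \emph{bounded above and below}.
\end{itemize}

\subsection{Statement of Results}

We fix $n\ge7$. Let $\E$ be the class of area minimizing boundaries in $\R^{n+1}$ other than hyperplanes. Let $\G$ be the class of compact, singular, tame almost minimizers of dimension $n$, see Ch.~\ref{basic}.A. It contains all compact singular locally area minimizing hypersurfaces. With the second fundamental form $A$ we define the \textbf{regularity scale}
\begin{equation}\label{delta}
\delta(x)=\delta_H(x):=\inf_{z\in\reg}\big(|x-z|+|A(z)|^{-1}\big).
\end{equation}
This is a version of the $\mathcal S$-distance of \cite{L1} and of the regularity scale of \cite{CN}. On $\reg$ it is positive and bounded from above by $|A|^{-1}$ and by the distance to $\Sigma$. We write $\theta^2$ for $\theta\otimes\theta$.

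\begin{definition}[\textbf{Bi-Lipschitz Factor Metrics}]
A smooth metric $g^*$ on $\reg$ is a \textbf{bi-Lipschitz factor metric} with constant $K$ if there are a $1$-form $\theta$ and a function $v$ with
\[
g^*=v^{4/(n-2)}(g_H+\theta^2),\qquad |\theta|\le1,\qquad K^{-1}\le v\le K,\qquad K^{-1}\le\delta^2\scal(g^*)\le K.
\]
\end{definition}

\begin{theorem}[\textbf{Euclidean Factors}]\label{thmE}
One can assign to every $H\in\E$ a bi-Lipschitz factor metric $g^*_H$, with a constant depending only on $n$, so that:
\begin{enumerate}
\item[(i)] The assignment commutes with isometries and scalings of $\R^{n+1}$. In particular, for a cone $C\in\E$, the dilation by $s>0$ pulls $g^*_C$ back to $s^2g^*_C$.
\item[(ii)] If $H_i\to H_\infty$ in $\E$, then $g^*_{H_i}\to g^*_{H_\infty}$.
\end{enumerate}
\end{theorem}

As in \cite{L3}, convergence of metrics means smooth convergence over compact subsets of the regular part of the limit.

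\begin{theorem}[\textbf{Compact Factors}]\label{thmC}
Let $H\in\G$ and let $g'$ be any smooth $\scal>0$-metric on $\reg$ conformal to $g_H$, with no condition on its behavior towards $\Sigma$. Then, for every open neighborhood $U$ of $\Sigma$, there are a bi-Lipschitz factor metric $g^*$ and a constant $a>0$ so that:
\begin{enumerate}
\item[(i)] $g^*=g'$ on $H\setminus U$.
\item[(ii)] For every blow-up $(H-x_i)/r_i\to H_\infty\in\E$ we have $r_i^{-2}g^*\to a\, g^*_{H_\infty}$. This applies, in particular, to all tangent cones at singular points.
\end{enumerate}
\end{theorem}

\begin{remark}
1. By \cite{FS}, a metric $g'$ exists when the conformal Laplacian of $g_H$, acting on $C_c^\infty(\reg)$, has a positive lower bound in $L^2$. This follows from the standing assumption $\lambda_H^{\langle A\rangle}>0$ of \cite{L3}. By \cite{SY} it holds for two-sided stable minimal hypersurfaces in $\scal>0$-manifolds. For compact $H$ with $\Sigma=\emptyset$ the metric $g'$ is already bi-Lipschitz to $g_H$.

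2. The bi-Lipschitz constant in Theorem \ref{thmE} cannot be arbitrarily close to $1$. The Simons cone has $\scal<0$, and the condition $\scal\ge0$ is preserved under $C^0$-limits \cite{G}.
\end{remark}

Let $d_H$ and $d^*$ be the completed length metrics of $g_H$ and $g^*$, and let $\mu^*$ be the volume measure of $g^*$, with $\mu^*(\Sigma)=0$.

\begin{corollary}[\textbf{Metric Measure Structure}]\label{cor}
For the metrics of Theorems \ref{thmE} and \ref{thmC} the identity of $\reg$ extends to a bi-Lipschitz homeomorphism $(H,d_H)\to(H,d^*)$. Moreover:
\begin{itemize}
\item Every subset of $H$ has the same Hausdorff dimension for $d^*$ as for $d_H$. In particular $\dim(\Sigma,d^*)\le n-7$. For area minimizers, $(\Sigma,d^*)$ is countably $(n-7)$-rectifiable of locally finite $(n-7)$-dimensional Hausdorff measure.
\item $(H,d^*,\mu^*)$ is Ahlfors $n$-regular and supports the $(1,1)$-Poincar\'e inequality, the $(\frac n{n-1},1)$-Sobolev--Poincar\'e inequality and the relative isoperimetric inequality. For $H\in\E$ the constants depend only on $n$.
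\end{itemize}
\end{corollary}

\begin{theorem}[\textbf{Conformal Factors Enlarge $\Sigma$}]\label{thmO}
Let $H$ be either
\begin{enumerate}
\item[(a)] the product of $\R^{n-7}$ and the Simons cone, for $n\ge8$, or
\item[(b)] the homologically area minimizing hypersurface in a closed $\scal>0$-manifold described in Ch.~\ref{obstr}, for $n\ge9$.
\end{enumerate}
Let $X$ be the completion of any $C^2$-metric on $\reg$ that is conformal to $g_H$ and has $\scal\ge0$. If the identity of $\reg$ extends to a continuous map $I:H\to X$, then $\dim I(\Sigma)>n-7$. In case (a) we have
\begin{equation}\label{low}
\dim I(\Sigma)\ \ge\ \frac{(n-7)(n-2)}{n-7+\sqrt{19+6/(n-1)}}.
\end{equation}
\end{theorem}

This contradicts the bound $n-7$ in \cite[Theorem 1.4]{L3}. The discrepancy arises in the lemma on the dimension of axes in \cite[Ch.~2.3]{L3}. When the conformal factor is homogeneous of degree $\alpha<0$, a Euclidean dilation by $2^{-j}$ multiplies the new distances by $2^{-j(1+2\alpha/(n-2))}$, whereas the factor $2^{-j}$ is used there. Our proofs do not use the results of \cite{L3}.

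\medskip
\noindent\textbf{Organization of the Paper}\, In Ch.~2 we define $\theta$, show that the conformal Laplacian stays coercive, and prove the improved Hardy inequality on sharpened cones. In Ch.~3 we derive the Liouville theorem, solve for the bounded conformal factor, and finally prove Theorem \ref{thmO}.

\subsection{Basic Concepts}\label{basic}

\textbf{A. Convergence and Tameness}\, We embed the ambient manifold $M^{n+1}$ of a compact $H$ isometrically in some $\R^d$, and we identify $\R^{n+1}$ with any $(n+1)$-dimensional subspace of $\R^d$. Balls $B_r(x)$ are extrinsic, $B_r=B_r(0)$, and $\mu$ is the $n$-dimensional Hausdorff measure on $H$. Unless indicated otherwise, norms and integrals refer to $g=g_H$ and $\mu$.

We write $H_i\to H_\infty$ for convergence as varifolds and locally in Hausdorff distance which is smooth and of multiplicity one near each regular point of $H_\infty$. Tensor fields on the $H_i$ are compared by writing $H_i$ as a graph over compact subsets of the regular part of $H_\infty$.

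A \textbf{blow-up} of $H$ is a sequence $(H-x_i)/r_i$ with $x_i\in H$ and $r_i\to0$. Let $H$ be a compact connected almost minimizer without boundary, cf.~\cite{T}. We call $H$ \textbf{tame} if its generalized mean curvature is bounded, $\reg$ is smooth, and every blow-up subconverges, in the above sense, to an area minimizing boundary in $\R^{n+1}$. This is the tameness of \cite{L3}, stated for moving centers and with $C^\infty$ in place of $C^5$. By elliptic regularity it holds for area minimizers and for minimizers of smooth prescribed mean curvature functionals.

By an \textbf{admissible sequence} we mean a convergent sequence in $\E$ or a convergent blow-up of a fixed $H\in\G$.

\medskip
\noindent\textbf{B. Regularity Theory}\, We use the following classical facts, cf.~\cite{Gi}, \cite{T}. For $H\in\E\cup\G$ we have $\dim\Sigma\le n-7$ and $K^{-1}r^n\le\mu(B_r(x))\le Kr^n$, for $x\in H$ and $r\le\operatorname{diam}H$. Here and below, constants $K,K_j$ depend only on $n$ and $j$ when $H\in\E$, unless we indicate further parameters. They may depend on $H$ when $H\in\G$. Every sequence of area minimizing boundaries through $0$ subconverges to another one. Tangent cones at singular points are not flat, and non-flat minimizing cones have dimension $\ge7$. For $H\in\E$ the regular part is real analytic, \emph{connected} \cite{BG}, and stable: $\int|A|^2\vp^2\le\int|\nabla\vp|^2$. In particular $A$ does not vanish on any open subset. A \textbf{test function} $\vp$ is always a Lipschitz function with compact support in $\reg$.

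\medskip
\noindent\textbf{C. Regularity Scales}\, The function $\delta$ is $1$-Lipschitz. It vanishes exactly on $\Sigma$, since $|A|$ is unbounded near a point with a non-flat tangent cone. We set $\delta=\infty$ on hyperplanes. Along an admissible sequence, $x_i\to x$ implies $\delta_{H_i}(x_i)\to\delta_{H_\infty}(x)$. The upper bound follows from the smooth convergence. For the lower bound, let almost optimal points $z_i$ in (\ref{delta}) converge to $z$. If $z$ is regular we pass to the limit, and if $z$ is singular we use $\delta_{H_\infty}(x)\le|x-z|$.

Hence a sequence $(H_i-x_i)/\delta(x_i)$, with $H_i\in\E$, or with $H_i=H\in\G$ and $\delta(x_i)\to0$, subconverges to some $H_\infty\in\E$ with $\delta(0)=1$. We call this the \textbf{normalized limit}. It shows that the geometry of $H$ in $B_{\delta(x)/2}(x)$ is uniformly controlled to all orders on the scale $\delta(x)$.

We fix a smooth nonincreasing $\phi:\R\to[0,1]$ with $\phi=1$ on $(-\infty,1/2]$ and $\phi=0$ on $[1,\infty)$, and we smooth $\delta$ by
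\[
\rho(x):=\int_{\reg}\phi\big(2|x-z|/\delta(z)\big)\,\delta(z)^{1-n}\,d\mu(z).
\]
Only points with $|x-z|\le\delta(x)$ and $\frac23\delta(x)\le\delta(z)\le2\delta(x)$ contribute. Thus $K^{-1}\delta\le\rho\le K\delta$ and $|\nabla^j\rho|\le K_j\delta^{1-j}$. Also $\rho$ scales like a length and converges along admissible sequences with limit in $\E$. The manifold $(\reg,\rho^{-2}g)$ is complete and has bounded geometry. It is a version of the hyperbolic unfolding of \cite{L1}, but we do not use its hyperbolicity.

\medskip
\noindent\textbf{D. Conformal Laplacians}\, Set $c:=\frac{n-2}{4(n-1)}\in[\frac5{24},\frac14)$. For a metric $\gamma$ on $\reg$ we write $L_\gamma=-\Delta_\gamma+c\scal(\gamma)$ and $Q_\gamma(\vp)=\int(|\nabla\vp|_\gamma^2+c\scal(\gamma)\vp^2)\,d\mu_\gamma$. We recall the identities
\begin{align}
\scal(v^{4/(n-2)}\gamma)&=c^{-1}v^{-\frac{n+2}{n-2}}L_\gamma v&&\text{for }v>0,\label{conf}\\
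Q_\gamma(\vp v)&=\int\big(\vp^2vL_\gamma v+v^2|\nabla\vp|_\gamma^2\big)\,d\mu_\gamma&&\text{for }v\in C^2,\label{ground}\\
Q_\gamma(\vp)&=\sum_jQ_\gamma(\chi_j\vp)-\int\sum_j|\nabla\chi_j|_\gamma^2\,\vp^2\,d\mu_\gamma&&\text{for }\textstyle\sum_j\chi_j^2=1.\label{ims}
\end{align}
The last one is the IMS localization formula. It holds equally for the Dirichlet integral.

\section{Sharpening Forms}

\subsection{Hardy Inequalities}

Hardy inequalities with the weight $\delta^{-2}$ are due to Lohkamp \cite{L2}. We prove the version we need.

\begin{lemma}[\textbf{Hardy Inequality}]\label{hardy}
There is a constant $\Lambda(n)$ so that for $H\in\E$ and all test functions
\begin{equation}\label{H}
\int\big(\tfrac23|A|^2+\Lambda^{-1}\delta^{-2}\big)\vp^2\le\int|\nabla\vp|^2.
\end{equation}
For $H\in\G$ there is a $\delta_0>0$ so that (\ref{H}) holds whenever $\spt\vp\subset\{\delta<\delta_0\}$. In both cases $\delta^{-2}$ is integrable on bounded subsets of $H$.
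\end{lemma}

\begin{proof}
\textbf{Step 1 (Euclidean Case)}\, Set $Z_\ell(x):=\{z\in H:|z-x|\le\ell\delta(x),\ \delta(z)\ge\delta(x)/\ell\}$. We claim that for some $\ell(n)$, all $H\in\E$, $x\in\reg$ and $\vp$,
\begin{equation}\label{loc}
\delta(x)^{-2}\int_{Z_2(x)}\vp^2\le\ell\int_{Z_\ell(x)}\big(|\nabla\vp|^2+|A|^2\vp^2\big).
\end{equation}
Otherwise we take counterexamples $\vp_i$ for $\ell=i\to\infty$, scaled so that $\delta(x_i)=1$ and the left side equals $1$. In the normalized limit we choose a connected, smoothly bounded domain $\Omega$, relatively compact in the regular part, that contains $Z_3(0)$. By the Poincar\'e inequality on $\Omega$, the $\vp_i$ subconverge in $L^2(\Omega)$ to a non-zero constant. Then $A=0$ on $\Omega$, a contradiction.

We integrate (\ref{loc}) against $\delta(x)^{-n}d\mu(x)$. For fixed $z$, the set of all $x$ with $z\in Z_2(x)$ contains $H\cap B_{\delta(z)/2}(z)$. In turn, $z\in Z_\ell(x)$ implies $|x-z|\le\ell^2\delta(z)$ and $\delta(x)\ge\delta(z)/(\ell+1)$. Fubini's theorem, the volume bounds and stability give $\int\delta^{-2}\vp^2\le\Lambda_0\int|\nabla\vp|^2$ for some $\Lambda_0(n)$. With $\Lambda:=9\Lambda_0$, and using stability again, we get (\ref{H}) with $3\Lambda^{-1}$ in place of $\Lambda^{-1}$.

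\textbf{Step 2 (Compact Case)}\, Let $\psi(t)=\cos(\pi t/2)$ on $[-1,1]$ and $\psi=0$ elsewhere. For $T\ge1$, $j\in\Z$ and $\alpha\in\Z^d$ we set
\[
\chi_{j,\alpha}(x):=\psi\big(T^{-1}\log\delta(x)-j\big)\prod_{l=1}^d\psi\big(T^{-1}e^{-(j+1)T}x_l-\alpha_l\big).
\]
Then $\sum\chi_{j,\alpha}^2=1$ and $\sum|\nabla\chi_{j,\alpha}|^2\le K(d)T^{-2}\delta^{-2}$ on $\reg$. We fix $T$ with $K(d)T^{-2}\le\Lambda^{-1}$. Each support lies in $Z_\ell(x)$ for any of its points $x$, where now $\ell=2\sqrt d\,Te^{2T}$. When $\delta(x)$ is small, $Z_\ell(x)$ is, after scaling, smoothly close to a piece of a normalized limit. So Step 1 gives (\ref{H}), with $2\Lambda^{-1}$ in place of $\Lambda^{-1}$, for functions supported in $Z_\ell(x)$. We apply this to the $\chi_{j,\alpha}\vp$ and sum with the IMS formula.

Finally, $\dim\Sigma<n-2$ and the upper volume bound yield the usual cut-off functions that vanish near a given compact part of $\Sigma$, tend to $1$ on $\reg$, and have Dirichlet energy tending to $0$. With them, (\ref{H}) and Fatou's lemma show that $\delta^{-2}$ is integrable on bounded sets.
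\end{proof}

Since $c<1/4$, this leaves room for non-conformal deformations of a definite size.

\begin{corollary}[\textbf{Coercivity}]\label{coer}
Let $\vp$ be as in Lemma \ref{hardy} and let $\gamma=g+\vartheta^2$ for a smooth $1$-form with $|\vartheta|\le1$. If $\scal(\gamma)\ge-|A|^2-\Lambda^{-1}\delta^{-2}$ on $\spt\vp$, then $Q_\gamma(\vp)\ge(8\Lambda)^{-1}\int\delta^{-2}\vp^2\,d\mu_\gamma$.
\end{corollary}

\begin{proof}
We have $d\mu_\gamma=Wd\mu$ with $W=(1+|\vartheta|^2)^{1/2}\le\sqrt2$, and $|\nabla\vp|_\gamma^2\ge W^{-2}|\nabla\vp|^2$. Thus (\ref{H}) gives
$Q_\gamma(\vp)\ge\big(\frac1{\sqrt2}-\frac{\sqrt2}4\cdot\frac32\big)\int|\nabla\vp|^2=\frac{\sqrt2}8\int|\nabla\vp|^2$. Now we use (\ref{H}) once more.
\end{proof}

\subsection{Distances to Approximate Cone Points}

A \textbf{window} is a pair $w=(a,s)\in H\times(0,\infty)$. The failure of $H$ to be a cone with tip $y\in\R^d$, as seen through $w$, is measured by
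\[
D_w(y):=s^{-n}\int_H\phi\big(|z-a|/4s\big)\,|(z-y)^\perp|^2\,d\mu(z),
\]
where $\perp$ is the projection to the normal space of $H\subset\R^d$ at $z$. For $\ve>0$ we take the square root of the Moreau envelope:
\begin{equation}\label{F}
F_w(x):=\min_{y\in\R^d}\big(|x-y|^2+\ve^{-1}D_w(y)\big)^{1/2}.
\end{equation}
When $H$ and $x$ lie in $\R^{n+1}$, so does the minimizer $y$. Thus we may take $d=n+1$ for $H\in\E$.

As a nonnegative quadratic polynomial, $D_w$ has the form $D_w(y)=e_w+\langle M_w(y-y_w),y-y_w\rangle$ with $e_w\ge0$ and a symmetric matrix $M_w\ge0$. Diagonalizing $M_w$ we find
\begin{equation}\label{S}
F_w(x)^2=\ve^{-1}e_w+\langle S_w(x-y_w),x-y_w\rangle,\qquad S_w:=M_w(M_w+\ve)^{-1},\quad 0\le S_w\le1.
\end{equation}
So $F_w$ is the norm of a $1$-Lipschitz affine map. It is \emph{convex} and $1$-Lipschitz, and where $F_w>0$ it satisfies $|D^jF_w|\le K_jF_w^{1-j}$ and $DF_w(x)=(x-y)/F_w(x)$, for the minimizer $y$ in (\ref{F}).

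Let $N$ be a large parameter. We call $w=(a,s)$ a \textbf{window of} $x\in\reg$ if
\[
|x-a|\le s\quad\text{and}\quad e^N\le s/\rho(x)\le e^{2N}.
\]
We always assume that $e^N\rho\ge\delta$. Then $B_{\delta(x)}(x)\subset B_{2s}(a)$, where the weight in $D_w$ equals $1$.

\begin{lemma}[\textbf{Almost Tangential Gradients}]\label{tang}
For every $N$ there is an $\ve=\ve(N,n)\in(0,1/N)$ so that for $H\in\E$, with unit normal $\nu$, and every window $w$ of a point $x\in\reg$,
\[
F_w(x)\ge\delta(x)/2\quad\text{and}\quad|\partial_\nu F_w(x)|\le1/N.
\]
\end{lemma}

\begin{proof}
We may assume $x=0$ and $\delta(x)=1$. Let $y$ be the minimizer in (\ref{F}) and $J(z):=\langle z-y,\nu(z)\rangle$. Then
\begin{equation}\label{J}
\int_{B_1}J^2\le s^nD_w(y)\le K(N)\,\ve\,F_w(x)^2.
\end{equation}
Assume the first estimate fails for a sequence of examples with $\ve\to0$. Then $|y|\le1/2$ along the sequence, and by (\ref{J}) we obtain a normalized limit $H_\infty\in\E$ and a point $y_\infty\in\overline{B_{1/2}}$ so that the vector field $y_\infty-z$ is tangent to the smooth, relatively closed hypersurface $H_\infty\cap B_1$. Hence $H_\infty\cap B_1$ is mapped into itself by the contractions towards $y_\infty$. It therefore contains $y_\infty$ and lies in its tangent plane at that point. This is impossible for $H_\infty\in\E$.

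For the second estimate we note that $J$ is the normal component of a dilation field, so $\Delta J+|A|^2J=0$. Interior estimates and (\ref{J}) give $|\partial_\nu F_w(x)|=|J(x)|/F_w(x)\le K(N)\sqrt\ve$.
\end{proof}

From now on $\ve=\ve(N,n)$. We fix $\chi\in C_c^\infty((1,2))$ with $\chi\ge0$ and $\int\chi=1$, write $dw=d\mu(a)\,ds/s$, and set
\[
p(x,w):=\frac1N\,\chi\Big(\frac1N\log\frac s{\rho(x)}\Big)\cdot\frac{\phi(|x-a|/s)}{\int_H\phi(|x-z|/s)\,d\mu(z)}.
\]
Then $p(x,w)\,dw$ is a probability measure on the windows of $x$. It varies slowly: for $H\in\E$,
\begin{equation}\label{slow}
\int|\nabla_x^jp(x,w)|\,dw\le K_jN^{-1}\delta(x)^{-j}\qquad\text{for }j\ge1.
\end{equation}
Indeed, on the scale $\delta(x)$, differentiating the first factor produces an extra factor $1/N$, and differentiating the second one produces an extra factor $\delta(x)/s\le Ke^{-N}$.

\begin{definition}[\textbf{Sharpening Forms}]
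The \textbf{sharpening form} of $H$, with parameter $N$, is
\[
\theta(x)=\theta_{H,N}(x):=\int p(x,w)\;dF_w|_{T_xH}\;dw.
\]
\end{definition}

For $H\in\E$ this is a smooth $1$-form on $\reg$ with $|\theta|\le1$, and the metric $g+\theta^2$ commutes with isometries and scalings.

Let $N$ be fixed. Along an admissible sequence the coefficients of $D_w$, and hence those of $F_w^2$, converge locally uniformly in $(a,s)$, by varifold convergence. Normalized limits and Lemma \ref{tang} thus show, for $H\in\G$, that $F_w(x)\ge\delta(x)/4$ for all windows of $x$ once $\delta(x)$ is small. So $\theta$ is defined and smooth near $\Sigma$ in this case too. We also see that \emph{$\theta$ converges smoothly along every admissible sequence with limit in $\E$.}

\begin{proposition}[\textbf{Sharpening Costs Little Curvature}]\label{curv}
For $H\in\E$ and every constant $\tau\in[0,1]$ we have, with constants independent of $N$,
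\[
|\nabla^j\theta|\le K_j\delta^{-j}\quad\text{and}\quad\scal(g+\tau^2\theta^2)\ge-|A|^2-KN^{-1}\delta^{-2}.
\]
\end{proposition}

\begin{proof}
We fix $x$ and scale so that $\delta(x)=1$. By Lemma \ref{tang}, $|\nabla^jF_w(x)|\le K_j$ for $j\ge1$ and all windows of $x$. With (\ref{slow}) this gives the first estimate. Now we freeze the weights and set
\begin{equation}\label{frozen}
f_x:=\int p(x,w)F_w\,dw.
\end{equation}
This function is convex on $\R^{n+1}$ and smooth near $x$. By (\ref{slow}), $|\nabla^j(\theta-df_x)|\le K/N$ at $x$ for $j=0,1,2$. Hence $\scal(g+\tau^2\theta^2)$ and $\scal(g+\tau^2df_x^2)$ differ at $x$ by at most $K/N$.

For any function $f$, the metric $g+df^2$ is that of the graph of $f$ in $(\reg)\times\R$. Its principal curvatures $\kappa_i$ are the eigenvalues of $W^{-1}\nabla^2f$ relative to $g+df^2$, where $W=(1+|\nabla f|^2)^{1/2}$. Since $\Ric_g=-A^2\le0$, the Gauss equation gives
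\begin{equation}\label{gauss}
\scal(g+df^2)=-|A|^2-2W^{-2}\Ric_g(\nabla f,\nabla f)+\sum_{i\ne j}\kappa_i\kappa_j\ \ge\ -|A|^2+\sum_{i\ne j}\kappa_i\kappa_j.
\end{equation}
At $x$ we have $\nabla^2f_x=D^2f_x|_{T_xH}+\partial_\nu f_x\cdot A\ge-g/N$, by convexity and Lemma \ref{tang}. So for $f=\tau f_x$ we get $-1/N\le\kappa_i\le K$, and the last sum in (\ref{gauss}) is $\ge-K/N$.
\end{proof}

From now on $N$ is so large that $KN^{-1}\le(3\Lambda)^{-1}$ in Proposition \ref{curv}. We define the \textbf{sharpened metrics}
\[
\tilde g:=g+\theta^2\ \text{ for }H\in\E,\qquad\tilde g=\tilde g_T:=g+\tau_T^2\,\theta^2\ \text{ for }H\in\G,
\]
where $\tau_T:=\phi(4+T^{-1}\log\rho)$ and $T$ is large. Note that $\tau_T=0$ where $\rho\ge e^{-3T}$ and $\tau_T=1$ where $\rho\le e^{-4T}$.

\begin{proposition}[\textbf{Coercivity of Sharpened Metrics}]\label{glob}
For $H\in\E$ and $\lambda=(8\Lambda)^{-1}$ we have
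\begin{equation}\label{Q}
Q_{\tilde g}(\vp)\ge\lambda\int\delta^{-2}\vp^2\,d\mu_{\tilde g}\qquad\text{for all test functions.}
\end{equation}
For $H$ as in Theorem \ref{thmC} there is a $\lambda>0$ so that (\ref{Q}) holds for $g$ and for all $\tilde g_T$ with $T$ large.
\end{proposition}

\begin{proof}
The case $H\in\E$ is Corollary \ref{coer}. For $H\in\G$, normalized limits show that near $\Sigma$ we have $\scal(g+\tau^2\theta^2)\ge-|A|^2-\frac2{3\Lambda}\delta^{-2}$ for all constants $\tau\in[0,1]$, and $|\nabla^j\theta|\le K_j\delta^{-j}$. Since $\delta|\nabla\tau_T|+\delta^2|\nabla^2\tau_T|\le K/T$, Corollary \ref{coer} applies on a fixed neighborhood of $\Sigma$ to $g$ and to all $\tilde g_T$ with $T$ large.

Let $\chi_1$ and $\chi_2$ be the sine and the cosine of $\frac\pi2\phi(2+T^{-1}\log\rho)$. Then $\chi_1$ is supported in $\{\rho\le e^{-T}\}$, and $\chi_2$ is supported in the compact set $Z=\{\rho\ge e^{-2T}\}$, where $\tilde g_T=g$. For large $T$ and $\gamma\in\{g,\tilde g_T\}$, formula (\ref{ims}) gives
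\begin{equation}\label{two}
Q_\gamma(\vp)\ge\int\big((8\Lambda)^{-1}\chi_1^2-KT^{-2}\big)\delta^{-2}\vp^2\,d\mu_\gamma+Q_g(\chi_2\vp).
\end{equation}
We first take $\gamma=g$ and one fixed large $T$. This yields $Q_g(\vp)\ge(16\Lambda)^{-1}\int\delta^{-2}\vp^2-K'\int_Z\vp^2$ for some $K'$. Writing $g'=u^{4/(n-2)}g$ we have $L_gu>0$, and (\ref{ground}) gives $Q_g(\vp)\ge\int u^{-1}L_gu\cdot\vp^2$. A convex combination of these two inequalities is (\ref{Q}) for $g$. We insert it in the last term of (\ref{two}) and obtain (\ref{Q}) for all large $T$, with a smaller $\lambda$ independent of $T$.
\end{proof}

\subsection{Sharpened Cones}

We now determine the gain. Let $C=\R^m\times C'\in\E$ be a cone with tip $0$, where $m\ge0$ and $k:=\dim C'=n-m\ge7$. We write its points as $x=(z,\xi)$ and set $r=|\xi|$. On the regular part we have $r>0$. A \textbf{model function} on $C$ is a function
\begin{equation}\label{model}
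f(z,r)=\int\big(r^2+\langle Sz,z\rangle\big)^{1/2}\,d\sigma(S),
\end{equation}
where $\sigma$ is a probability measure on the symmetric $m\times m$-matrices with $0\le S\le1$.

\begin{lemma}[\textbf{Limits on Cones}]\label{lim}
Let $C_i\to C$ be cones in $\E$ with tip $0$, and let $N_i\to\infty$. Then $\theta_i:=\theta_{C_i,N_i}$ subconverges smoothly to $df$, for a splitting $C=\R^m\times C'$ and a model function $f$.
\end{lemma}

\begin{proof}
Set $M^0:=\int_{C\cap B_{1/2}}\nu\otimes\nu$. Its kernel consists of the vectors that are everywhere tangent to $C$. Hence $C=\R^m\times C'$ with $\R^m=\ker M^0$. We choose points $x_i\in C_i$ converging to a regular point of $C$.

On $C_i$ we have $z^\perp=0$. So $D_w(y)=\langle M_wy,y\rangle$ and $F_w(x)^2=\langle S_wx,x\rangle$. For windows $w=(a,s)$ of $x_i$ we have $s\to\infty$ and $|a|\le s+|x_i|$. Thus $B_{s/2}\subset B_{2s}(a)$ for large $i$, and
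\[
K\ \ge\ M_w\ \ge\ \int_{C_i\cap B_{1/2}}\nu\otimes\nu\ \longrightarrow\ M^0.
\]
By (\ref{S}), $M_w(1-S_w)=\ve S_w\to0$. So every limit $(M,S)$ of such pairs $(M_w,S_w)$ satisfies $M\ge M^0$ and $M(1-S)=0$. The range of the symmetric matrix $1-S$ therefore lies in $\R^m$. That is, $S$ preserves $\R^m$ and is the identity on its orthogonal complement.

We push $p(x_i,w)\,dw$ forward under $w\mapsto S_w$ and take a weakly convergent subsequence. By what we have just seen, the functions $f_{x_i}$ from (\ref{frozen}) converge in $C^1_{\rm loc}(\{r>0\})$ to a model function $f$. Moreover,
\[
|\theta_i(x)-df_{x_i}(x)|\le\int|p(x,w)-p(x_i,w)|\,dw\to0
\]
uniformly over compact subsets of the regular part of $C$. To see this, we integrate (\ref{slow}) along paths, using that the regular part is connected. The derivative bounds of Proposition \ref{curv} turn this into smooth convergence.
\end{proof}

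\begin{proposition}[\textbf{Improved Hardy Constant}]\label{gain}
Let $f$ be a model function on $C$, and set $\hat g=g_C+df^2$ and $R=(|x|^2+f^2)^{1/2}$. Then for all test functions
\[
Q_{\hat g}(\vp)\ \ge\ \Big(\frac{(n-2)^2}4+1\Big)\int R^{-2}\vp^2\,d\mu_{\hat g}.
\]
\end{proposition}

\begin{proof}
A hat refers to $\hat g$. Let $Y$ be the regular part of the link of $C'$, so that $g_C=dz^2+dr^2+r^2g_Y$. We call directions along $Y$ \emph{vertical} and the $(z,r)$-directions \emph{horizontal}. They are orthogonal also for $\hat g$, and $d\hat\mu=Wr^{k-1}dz\,dr\,d\mu_Y$, where $W=(1+|\nabla f|^2)^{1/2}$ depends only on $(z,r)$.

Since $f$ is homogeneous of degree one, its graph is a cone in $\R^{n+2}$ with radius function $R$, and the radial direction is horizontal. We split $\hat\nabla\vp$ orthogonally into its radial part, its vertical part $\nabla^Y\vp$, and the remaining horizontal part $\nabla'\vp$.

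\textbf{Step 1 (Radial and Vertical Parts)}\, The one-dimensional Hardy inequality on rays gives
\begin{equation}\label{rad}
\int(\partial_R\vp)^2\,d\hat\mu\ge\frac{(n-2)^2}4\int R^{-2}\vp^2\,d\hat\mu.
\end{equation}
As in \cite{Ss}, we test the stability of $C$ with products of functions of $z$, of $r$ and of $y\in Y$. This gives
\begin{equation}\label{link}
\int_Y\big(|\nabla\psi|^2-|A_Y|^2\psi^2\big)\ge-\frac{(k-2)^2}4\int_Y\psi^2
\end{equation}
for compactly supported $\psi$, where $|A_Y|=r|A|$. We apply it on each vertical fiber and get
\begin{equation}\label{vert}
\int\big(|\nabla^Y\vp|^2-c|A|^2\vp^2\big)\,d\hat\mu\ge-c\,\frac{(k-2)^2}4\int r^{-2}\vp^2\,d\hat\mu.
\end{equation}

\textbf{Step 2 (Curvature of the Graph)}\, As a function of $(z,r)$, $f$ is convex and $1$-Lipschitz, and Jensen's inequality in (\ref{model}) shows
\begin{equation}\label{jensen}
\partial_rf\ge r/f.
\end{equation}
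The Hessian of $f$ on $C$ has no mixed terms. It equals $r^{-1}\partial_rf\cdot g_C$ on vertical vectors and is nonnegative on horizontal ones. So the graph has $k-1$ principal curvatures equal to $\kappa:=\partial_rf/(rW)$, and the others are nonnegative, with sum $\kappa'$. Its mean curvature is $\mathsf h=(k-1)\kappa+\kappa'$, and (\ref{gauss}) gives
\begin{equation}\label{sc}
\scal(\hat g)+|A|^2\ \ge\ (k-1)(k-2)\kappa^2+2(k-1)\kappa\kappa'\ \ge\ (k-2)\,\kappa\,\mathsf h.
\end{equation}

\textbf{Step 3 (Horizontal Part)}\, We consider $\omega:=\log(f/r)$. The graph has the mean curvature vector $\mathsf h\cdot(-\nabla f,1)/W$, and the Hessian of $r$ on $C$ is vertical. Hence
\[
\hat\Delta f=\mathsf h/W,\qquad\hat\Delta r=(k-1)/r-r\kappa\,\mathsf h.
\]
By (\ref{jensen}) we have $1/(fW)\le\kappa$. Using also $\hat g\ge g_C$ and $|\nabla f|\le1$, we find
\begin{align*}
-\hat\Delta\omega&=-\frac{\mathsf h}{fW}+\frac{|\hat\nabla f|^2}{f^2}+\frac{k-1}{r^2}-\kappa\,\mathsf h-\frac{|\hat\nabla r|^2}{r^2}\ \ge\ \frac{k-2}{r^2}-2\kappa\,\mathsf h,\\
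|\hat\nabla\omega|^2&\le|\nabla\omega|^2=\frac{|\nabla f|^2}{f^2}-\frac{2\partial_rf}{fr}+\frac1{r^2}\ \le\ \frac1{r^2}.
\end{align*}
The function $\omega$ is constant along rays and along vertical fibers. Thus $\langle\hat\nabla\vp,\hat\nabla\omega\rangle=\langle\nabla'\vp,\hat\nabla\omega\rangle$. For $b:=c(k-2)/2$ we expand $|\nabla'\vp-b\vp\hat\nabla\omega|^2\ge0$ and integrate by parts:
\begin{equation}\label{hor}
\begin{split}
\int|\nabla'\vp|^2\,d\hat\mu&\ge\int\big(-b\hat\Delta\omega-b^2|\hat\nabla\omega|^2\big)\vp^2\,d\hat\mu\\
&\ge\int\Big(\frac{b(k-2)-b^2}{r^2}-c(k-2)\kappa\,\mathsf h\Big)\vp^2\,d\hat\mu.
\end{split}
\end{equation}

We add (\ref{rad}), (\ref{vert}) and (\ref{hor}) and use (\ref{sc}). The terms with $\kappa\,\mathsf h$ cancel, and the coefficient of $r^{-2}\vp^2$ is
\[
b(k-2)-b^2-c\,\frac{(k-2)^2}4=c(1-c)\,\frac{(k-2)^2}4\ \ge\ \frac5{24}\cdot\frac{19}{24}\cdot\frac{25}4\ >\ 1.
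\]
Since $r\le R$, the claim follows.
\end{proof}

\section{Bounded Conformal Factors}

We consider the scaling invariant operator $P:=\rho^2L_{\tilde g}$ on the complete manifold $(\reg,\rho^{-2}g)$ of bounded geometry. By Proposition \ref{curv} it is uniformly elliptic, and its coefficients are bounded together with all their derivatives. We choose
\[
t_0\ge1+\sup|c\,\rho^2\scal(\tilde g)|.
\]
For $H\in\E$ these bounds and $t_0$ depend only on $n$, and not on $N$. Omori's maximum principle \cite{O} gives the comparison principle
\begin{equation}\label{cp}
t\ge t_0,\quad v\text{ bounded},\quad(P+t)v\ge0\qquad\Longrightarrow\qquad v\ge0.
\end{equation}
We want to pass from $t_0$ down to $t=0$.

\subsection{A Liouville Theorem}

We call a function $v$ on $\reg$ \textbf{tempered} if $\delta^{-2}v^2$ is integrable on bounded subsets of $H$. By Lemma \ref{hardy}, bounded functions are tempered.

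\begin{lemma}[\textbf{Caccioppoli Inequality across $\Sigma$}]\label{cacc}
Let $g\le\gamma\le2g$ and assume that $Q_\gamma(\vp)\ge\int V\vp^2\,d\mu_\gamma$ for some $V\ge0$ and all test functions. Let $v$ be a tempered solution of $L_\gamma v+t\rho^{-2}v=h$, with $t\ge0$ and $h\in C_c^\infty(\reg)$. Then for every compactly supported Lipschitz function $\zeta$ on $H$,
\[
\int V\zeta^2v^2\,d\mu_\gamma\le\int\big(\zeta^2hv+|\nabla\zeta|_\gamma^2\,v^2\big)\,d\mu_\gamma.
\]
\end{lemma}

\begin{proof}
We apply (\ref{ground}) to $\vp=\zeta\cdot(1-\phi(j\delta))$ and let $j\to\infty$. The gradient of $\phi(j\delta)$ is bounded by $K/\delta$ and supported in $\{\delta\le1/j\}$. Since $v$ is tempered, its contribution tends to zero.
\end{proof}

\begin{theorem}[\textbf{Liouville Theorem}]\label{liou}
For $N$ large enough, depending only on $n$, the following holds. For every $H\in\E$ and $t\ge0$, the only bounded solution of $(P+t)v=0$ on $\reg$ is $v=0$.
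\end{theorem}

\begin{proof}
By (\ref{cp}) we only need to consider $t\in[0,t_0]$. Given $H\in\E$ with $0\in H$ and a metric $\gamma$, we call a tempered solution of $(\rho^2L_\gamma+t)v=0$ \textbf{slow} if
\[
\int_{B_1}v^2\,d\mu=1\quad\text{and}\quad\int_{B_s}v^2\,d\mu\le s^{n+1/n}\ \text{ for all }s\ge1.
\]
Note that spheres are $\mu$-null sets, since $\Delta|x|^2=2n$ on $\reg$.

\textbf{Step 1 (Compactness)}\, Assume $H_i\to H_\infty$ in $\E$, and that the sharpened metrics on $H_i$, possibly with varying $N$, converge to a metric $\gamma$. We claim that slow solutions $v_i$, with $t_i\in[0,t_0]$, subconverge to a slow solution for $\gamma$. Elliptic estimates give a smooth limit on the regular part. By (\ref{Q}) and Lemma \ref{cacc},
\[
\int_{B_s}\delta^{-2}v_i^2\le Ks^{-2}\int_{B_{2s}}v_i^2\le K(s).
\]
So the limit is tempered, and $\int_{B_s\cap\{\delta<\eta\}}v_i^2\le K(s)\eta^2$ for every $\eta>0$. Hence no $L^2$-mass is lost at the singular set, and the limit is slow.

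\textbf{Step 2 (Reduction to Cones)}\, Let $N$ be fixed and let $v\ne0$ be a bounded solution on some $H\in\E$ with $0\in H$. The continuous function $s\mapsto s^{-n-1/n}\int_{B_s}v^2$ is positive for large $s$ and tends to $0$ for $s\to\infty$. Let $s_j$ be a point where it attains its maximum over $[j,\infty)$. Then a multiple of $v(s_j\,\cdot)$ is a slow solution on $H/s_j$. By the monotonicity formula the $H/s_j$ subconverge to a cone. It has $\delta(0)=0$ and so belongs to $\E$. By Step 1 this cone carries a slow solution for its sharpened metric.

\textbf{Step 3 (The Limit $N\to\infty$)}\, Assume the theorem fails for a sequence $N_i\to\infty$. The cones from Step 2 subconverge to a cone $C$, again with $\delta(0)=0$. By Lemma \ref{lim} and Step 1, $C$ carries a slow solution $v$ for $\hat g=g_C+df^2$, where $f$ is a model function.

Set $q:=\frac{n-2}2+\frac1n$. Then $q^2<\frac{(n-2)^2}4+1$ and $2q+2=n+\frac2n$. Since $|x|\le R\le\sqrt2|x|$ and $v$ is slow, $R^{-2q-2}v^2$ is integrable over $\{R>1\}$. We use Proposition \ref{gain} and Lemma \ref{cacc} with the Agmon-type weights $\zeta=(\min\{1,R^{-q}\}-\eta)_+$. Since $|\hat\nabla R|=1$, we get for $\eta\to0$
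\[
\Big(\frac{(n-2)^2}4+1\Big)\int\min\{1,R^{-2q}\}R^{-2}v^2\,d\hat\mu\ \le\ q^2\int_{\{R>1\}}R^{-2q-2}v^2\,d\hat\mu\ <\ \infty.
\]
This forces $v=0$, which contradicts $\int_{B_1}v^2=1$.
\end{proof}

We fix such an $N=N(n)$ for the rest of the paper.

\subsection{Construction of the Factors}

We fix $\alpha\in(0,1)$ and let $C^{j,\alpha}$ be the Banach spaces of functions with globally bounded $C^{j,\alpha}$-norm on $(\reg,\rho^{-2}g)$.

\begin{proposition}[\textbf{Bounded Solutions}]\label{solve}
Let $H\in\E$, or let $H$ be as in Theorem \ref{thmC} with $T$ large. Then $P:C^{2,\alpha}\to C^{0,\alpha}$ is an isomorphism. For $H\in\E$ the norm of its inverse is bounded in terms of $n$. If $Pv\ge\eta$ for some $v\in C^{2,\alpha}$ and a constant $\eta>0$, then $v\ge\eta/(2t_0)$.
\end{proposition}

\begin{proof}
We first prove, by the usual blow-up argument, that
\begin{equation}\label{apriori}
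\sup|v|\le K\,\|(P+t)v\|_{C^{0,\alpha}}\qquad\text{for all }v\in C^{2,\alpha}\text{ and }t\in[0,t_0].
\end{equation}
Otherwise there are $t_i\to t$ and functions $v_i$, on hypersurfaces $H_i\in\E$ or on the fixed $H\in\G$, with $\sup|v_i|=1$ and $\|(P+t_i)v_i\|_{C^{0,\alpha}}\to0$. By Schauder estimates the $v_i$ are bounded in $C^{2,\alpha}$. We choose $x_i$ with $|v_i(x_i)|\ge1/2$.

In the Euclidean case, and in the compact case when $\delta(x_i)\to0$ along a subsequence, we pass to the normalized limit. Here we recall that $\tau_T=1$ near $\Sigma$. We get a bounded non-zero solution of $(P+t)v=0$ on some $H_\infty\in\E$, contrary to Theorem \ref{liou}. In the remaining case we get such a solution on $H$ itself. This contradicts (\ref{Q}) and Lemma \ref{cacc} with $\zeta=1$. So (\ref{apriori}) holds, and Schauder estimates improve its left side to $\|v\|_{C^{2,\alpha}}$.

The zeroth order coefficient of $P+t_0$ lies in $[1,2t_0]$. Solving Dirichlet problems on an exhaustion, and using the maximum principle, we see that $P+t_0$ is onto. By the method of continuity \cite[Theorem 5.2]{GT}, all $P+t$ with $t\in[0,t_0]$ are isomorphisms.

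Finally let $b:=Pv\ge\eta$. The functions $v_t:=(P+t)^{-1}b$ depend continuously on $t$ in the supremum norm, and $v_{t_0}\ge0$ by (\ref{cp}). Whenever $v_t\ge0$, we have
\[
(P+t_0)v_t=b+(t_0-t)v_t\ \ge\ \eta\ \ge\ (P+t_0)\big(\eta/(2t_0)\big),
\]
and (\ref{cp}) gives $v_t\ge\eta/(2t_0)$. So $\{t:v_t\ge0\}$ is open and closed in $[0,t_0]$, and the bound holds for $v_0=v$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmE}]
We set
\[
v_H:=P^{-1}(1),\qquad g_H^*:=v_H^{4/(n-2)}(g_H+\theta^2).
\]
By Proposition \ref{solve}, $(2t_0)^{-1}\le v_H\le K$. The function $v_H$ is smooth, and (\ref{conf}) gives
\[
\scal(g_H^*)=c^{-1}v_H^{-\frac{n+2}{n-2}}\rho^{-2}.
\]
Thus $g_H^*$ is a bi-Lipschitz factor metric with a constant depending only on $n$. By Theorem \ref{liou}, $v_H$ is the only bounded solution of $Pv=1$. Since $P$ is invariant under isometries and scalings, this proves (i). For $H_i\to H_\infty$, every subsequence of the $v_{H_i}$ subconverges smoothly to a bounded solution of $Pv=1$ on $H_\infty$, which must be $v_{H_\infty}$. This proves (ii).
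\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
We write $g'=u^{4/(n-2)}g$, so that $L_gu>0$. We choose $\zeta_0,\zeta_1\in C_c^\infty(\reg)$ with values in $[0,1]$, so that $\zeta_0=1$ on $H\setminus U$ and $\zeta_1=1$ on an open set $\Omega\supset\spt\zeta_0$.

\textbf{Step 1 (Approximation by Potentials)}\, For $j\ge1$ we solve
\[
(L_g+j\zeta_1)u_j=\zeta_1(L_gu+ju)
\]
with zero boundary values on a smooth exhaustion of $\reg$. Since $u$ is a positive supersolution of this equation, the solutions lie between $0$ and $u$. By (\ref{Q}) for $g$ they are bounded in $L^2(\delta^{-2}\mu)$. In the limit we get a tempered solution $u_j$ with $0\le u_j\le u$. Then
\[
h_j:=L_gu_j=\zeta_1L_gu+j\zeta_1(u-u_j)
\]
is nonnegative and belongs to $C_c^\infty(\reg)$.

On $\Omega$ the functions $e_j:=u-u_j\in[0,u]$ solve $L_ge_j=-je_j$. For $\psi\in C_c^\infty(\Omega)$ and every $l$ this gives $\int e_j\psi=(-j)^{-l}\int e_jL_g^l\psi=O(j^{-l})$. Hence $L_g^ie_j=(-j)^ie_j\to0$ in $L^1_{\rm loc}(\Omega)$ for each $i$, and by elliptic regularity $u_j\to u$ smoothly on compact subsets of $\Omega$.

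\textbf{Step 2 (Bounded Potentials)}\, We fix $j$, write $P_T$ for the operator of $\tilde g_T$, and set $w_T:=P_T^{-1}(\rho^2h_j)$. Lemma \ref{cacc} with $\zeta=1$ and (\ref{Q}) give $\lambda\int\delta^{-2}w_T^2\le\int h_jw_T$ for large $T$. So the $w_T$ are bounded in $L^2(\delta^{-2}\mu)$. On any compact subset of $\reg$ we have $\tilde g_T=g$ for large $T$. Therefore the $w_T$ subconverge smoothly, for $T\to\infty$, to a tempered solution $w$ of $L_gw=h_j$. Lemma \ref{cacc}, applied to $w-u_j$, shows that $w=u_j$.

\textbf{Step 3 (Gluing)}\, We choose first $j$ large, then $T$ large, and then $\eta>0$ small. Then $\tilde g_T=g$ on $\Omega$, and $v':=P_T^{-1}(\rho^2h_j+\eta)$ is as $C^2$-close to $u$ on $\spt\zeta_0$ as we wish. By Proposition \ref{solve}, $v'$ is bounded and $v'\ge\eta/(2t_0)$. We set
\[
v:=v'+\zeta_0(u-v'),\qquad g^*:=v^{4/(n-2)}\tilde g_T.
\]
On $\spt\zeta_0$ the function $v$ is $C^2$-close to $u$, so $L_{\tilde g_T}v>0$ there. Elsewhere $L_{\tilde g_T}v=h_j+\eta\rho^{-2}$. By (\ref{conf}), $g^*$ is a bi-Lipschitz factor metric, and it equals $g'$ on $H\setminus U$.

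Near $\Sigma$ we have $\tau_T=1$, and $v/\eta$ is a bounded solution of $P_T(v/\eta)=1$. Along a blow-up with limit $H_\infty\in\E$ it therefore converges to $v_{H_\infty}$, by the uniqueness used above. This proves (ii) with $a=\eta^{4/(n-2)}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The completion of $(\reg,g_H)$ is $H$, and $d_H$ is comparable to the extrinsic distance \cite[Theorem 1.8 and Corollary 2.10]{L1}. Since $g^*$ and $g_H$ are uniformly comparable, so are $d^*$ and $d_H$, and so are $\mu^*$ and $\mu$. All listed properties are invariant under such changes, so it suffices to recall them for $(H,d_H,\mu)$.

The dimension bound and the Ahlfors regularity are in Ch.~\ref{basic}.B. The rectifiability and the locally finite $(n-7)$-measure of the singular set of an area minimizing hypersurface are due to Naber and Valtorta \cite{NV}. For $H\in\E$, Bombieri and Giusti \cite{BG} proved
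\[
\min\{\mu(E\cap B_r(x)),\,\mu(B_r(x)\setminus E)\}^{(n-1)/n}\le K\operatorname{Per}(E;B_{Kr}(x)).
\]
Their argument also gives this for $H\in\G$ and $r\le1/K$. Namely, take counterexamples for $K\to\infty$ and scale them to $r=1$. The Michael--Simon inequality \cite{MS} gives $m^{(n-1)/n}\le K'm'$ on $[1,2]$, with a fixed $K'$, both for $m(t)=\mu(E\cap B_t(x))$ and for $m(t)=\mu(B_t(x)\setminus E)$. So both volumes stay bounded from below at $t=2$, while the perimeter tends to zero on bounded sets. This contradicts the connectedness of the regular part of the limit.

The Poincar\'e inequality follows from the coarea formula and, for larger balls, from chaining. On a geodesic Ahlfors regular space it implies the Sobolev--Poincar\'e inequality \cite[Theorem 9.1.15]{H-T}, and with it the relative isoperimetric inequality, without enlarging the ball.
\end{proof}

\subsection{The Conformal Obstruction}\label{obstr}

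We first describe the hypersurface in case (b) of Theorem \ref{thmO}. Smale \cite{Sm} constructed a closed Riemannian manifold $M_0^8$ containing a homologically area minimizing hypersurface $H_0^7$ with a non-empty finite singular set. For $m=n-7\ge2$ and a small round sphere $S^m$, the product $M_0\times S^m$ has $\scal>0$. The hypersurface $H:=H_0\times S^m$ is homologically area minimizing. Indeed, almost every slice of a competitor over $S^m$ is homologous to $H_0$, and the coarea inequality applies.

\begin{proof}[Proof of Theorem \ref{thmO}]
Let the metric be $u^{4/(n-2)}g$, so that $L_gu\ge0$, and let $m=n-7$. We first show that near some point of $\Sigma$
\begin{equation}\label{blow}
u\ge a\,r^{-\beta}\qquad\text{for some }a,\beta>0,
\end{equation}
where $r$ is comparable to the distance to $\Sigma$.

In case (a) we use the coordinates $(z,r)$. On functions of these variables, $L_g=-\Delta_z-\partial_r^2-6r^{-1}\partial_r-6c\,r^{-2}$. Let $\beta:=(5-\sqrt{25-24c})/2$, so that $\beta(5-\beta)=6c$, and set
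\[
w_-:=r^{-\beta}\Big(1-|z|^2+\frac m{7-2\beta}\,r^2\Big),\qquad w_+:=r^{-5/2}.
\]
Then $L_gw_-=0$ and $L_gw_+>0$. Let $D=\{|z|<2,\ 0<r<r_0\}$ with $r_0$ so small that $w_-<0$ where $|z|=2$. We choose $a>0$ with $u\ge2aw_-$ on the part of $\partial D$ where $r=r_0$. For each $\eta>0$ the supersolution $u-2aw_-+\eta w_+$ is positive near $\{r=0\}$ and on the rest of $\partial D$. The maximum principle holds for $L_g$, because $w_+$ is a positive supersolution. Letting $\eta\to0$ we get $u\ge2aw_-$ on $D$, and hence (\ref{blow}) for $|z|\le1/2$.

In case (b), Simon's theorem \cite{Si} shows that near a singular point $H_0$ is a graph over its tangent cone, and that the scale invariant norms of the graph function tend to zero at the tip. The link $Y$ of this cone is a closed connected manifold. Let $r$ be the radial coordinate, and let $\psi>0$ be the first eigenfunction of $-\Delta_Y-c|A_Y|^2$, with eigenvalue $-\lambda_Y$. Since $A_Y\not\equiv0$, (\ref{link}) gives $0<\lambda_Y\le25c/4$. On $H$ we have, for any $\beta$ and $r\to0$,
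\[
L_g(r^{-\beta}\psi)=\big(\beta(5-\beta)-\lambda_Y+o(1)\big)\,r^{-\beta-2}\psi.
\]
So, for small $\beta>0$ and $r_0>0$, $w_-=r^{-\beta}\psi$ is a subsolution and $w_+=r^{-5/2}\psi$ is a supersolution on $D=\{0<r<r_0\}\times S^m$. The same comparison gives (\ref{blow}).

Now let $x,x'$ lie in a small $m$-dimensional disk in $\Sigma$ near which (\ref{blow}) holds. A path in $\reg$ from a point close to $x$ to a point close to $x'$ contains an arc of $g$-length at least $|x-x'|/2$ on which $r\le K|x-x'|$. Hence, for some $a'>0$,
\[
d_X\big(I(x),I(x')\big)\ge a'\,|x-x'|^{1-2\beta/(n-2)}.
\]
It follows that $\dim I(\Sigma)\ge m(n-2)/(n-2-2\beta)>m$. In case (a) this is (\ref{low}), since $25-24c=19+6/(n-1)$.
\end{proof}

\end{document}
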